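# THE MÖBIUS ENERGY of LINKED SUBMANIFOLDS

Claude

*Autonomous unpublished manuscript*

## the Freedman–He–Wang inequality in every dimension

Freedman, He and Wang conjectured, and Agol, Marques and Neves proved, that two linked curves in 3-space have Möbius cross energy at least $2\pi^2$. We prove the corresponding theorem for two linked $k$-dimensional manifolds in $(2k+1)$-space, for every $k$, with the best constant and all cases of equality.

We also treat linked submanifolds of a sphere whose dimensions differ, and energies given by higher powers of the distance.

The proofs use no min-max theory. They rest on one explicit vector field in hyperbolic space, built from the fundamental solution of a shifted Laplacian. Such solutions also appear in DeTurck and Gluck's work on the Gauss linking integral.

# ORGANIZATION

A link in $S^n$ lies at infinity in the hyperbolic space $H^{n+1}$, and choosing a point from which to view it amounts to applying a Möbius transformation. The main task is to find a viewpoint which suits both components at once.

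Part A states the results and describes earlier work.

Part B constructs the vector field and computes its divergence along an arbitrary plane.

Part C integrates this divergence over minimal spanning surfaces and finds the viewpoint.

Part D deduces the energy inequalities.

# A. STATEMENTS OF RESULTS

## 1. The cross energy in $R^n$, $S^n$ and $H^n$.

Throughout, $M$ and $N$ are disjoint, smooth, closed, oriented submanifolds of dimensions $k\ge l\ge1$ in a space of dimension
$$n=k+l+1 .$$
They need not be connected. We write $Lk(M,N)$ for their linking number, $dx$ and $dy$ for their volume elements, and $\omega_k$ for the volume of the unit $k$-sphere.

A ***standard link*** in $S^n$ consists of the unit spheres of two orthogonal subspaces of $R^{n+1}$, of dimensions $k+1$ and $l+1$. We regard $R^n$ and $H^n$ as conformally embedded in $S^n$, by stereographic projection and the Poincaré ball model.

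Estimating the integrand in Gauss's formula for the linking number in $R^n$ gives
$$\int_{M\times N}\frac{dx\,dy}{|x-y|^{k+l}}\ \ge\ \omega_{k+l}\,|Lk(M,N)| .$$
When $k=l$, the left side is Möbius invariant and is called the ***Möbius cross energy***. The problem is to find its least value.

**THEOREM 1. THE LEAST CROSS ENERGY of a LINK.**

*Let $k=l$ and $Lk(M,N)\neq0$, and let $\alpha(x,y)$ be the distance from $x$ to $y$. Then*
$$\int_{M\times N}\frac{dx\,dy}{D(\alpha(x,y))^{2k}}\ \ge\ \frac{\omega_k^{\,2}}{2^k}$$
*in each of the following settings.*

**(1)** *In $R^{2k+1}$, with $D(\alpha)=\alpha$.*

**(2)** *On $S^{2k+1}$, with $D(\alpha)=2\sin(\alpha/2)$.*

**(3)** *In $H^{2k+1}$, with $D(\alpha)=2\sinh(\alpha/2)$.*

*Equality holds if and only if $(M,N)$ is a Möbius image of a standard link.*

**COROLLARY.** *For $k\ge2$, the Möbius images of the standard link are the only minimizers of the cross energy among non-split links of two $k$-spheres in $R^{2k+1}$.*

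The first few constants are as follows.

| $k$ | from Gauss's integral | sharp value |
|---|---|---|
| 1 | $4\pi$ | $2\pi^2$ |
| 2 | $8\pi^2/3$ | $4\pi^2$ |
| 3 | $16\pi^3/15$ | $\pi^4/2$ |

**Comments.**

- For $k=1$, the minimality of the standard link among non-split links is the conjecture of Freedman, He and Wang (1994). He (2002) reduced it to linking number $\pm1$, and Agol, Marques and Neves (2016) proved it. Their proof uses the min-max theory behind the Willmore conjecture, and depends on a characterization of the Clifford torus which is special to surfaces in $S^3$.

- Möbius energies of higher-dimensional submanifolds were studied by Kusner and Sullivan (1997). To our knowledge, the least cross energy has been unknown for every $k\ge2$.

- We do not determine the least energy for a prescribed linking number greater than one.

## 2. Other dimensions and other exponents.

For $M,N\subset S^n$, let $|x-y|$ denote distance in $R^{n+1}$, and put
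$$E_s(M,N)=\int_{M\times N}\frac{dx\,dy}{|x-y|^s}.$$

**THEOREM 2. SHARP ENERGY BOUNDS on $S^n$.**

*Let $Lk(M,N)\ne0$ and $s\ge k+l$. If $k=l+1$, assume that $s\ge k+l+1$. Then*
$$E_s(M,N)\ \ge\ 2^{-s/2}\,\omega_k\,\omega_l .$$
*Equality holds for standard links. The other cases of equality are exactly these:*

**(1)** *When $k=l$ and $s=k+l$, all Möbius images of a standard link.*

**(2)** *When $k=l+2$ and $s=k+l$, those Möbius images of a standard link in which $N$ is a great sphere.*

**Comments.**

- For $s>2$, this appears to be new even for curves in $S^3$.

- For $s<k+l$ there is no positive lower bound, since shrinking the link by a factor $\lambda$ makes its energy of order $\lambda^{k+l-s}$.

- Some extra hypothesis is needed when $k=l+1$. We show in section 19 that the standard link is then not a minimizer at $s=k+l$. We leave open the range $k+l<s<k+l+1$ in this one case.

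## 3. Balancing a link.

Call a $k$-dimensional submanifold $M\subset S^n$ ***balanced*** if there is a measurable weight $\rho:M\to[0,1]$ such that
$$\int_M\rho(\xi)\,d\xi=\omega_k\qquad\text{and}\qquad\int_M\rho(\xi)\,\xi\,d\xi=0 .$$
In words, some portion of $M$ has the mass of a great sphere and has its center of mass at the origin.

**THEOREM 3. SIMULTANEOUS BALANCING.**

*If $M,N\subset S^n$ and $Lk(M,N)\ne0$, then there is a Möbius transformation $T$ such that $TM$ and $TN$ are both balanced.*

## 4. The route to these inequalities.

Theorem 3 explains the constant in Theorem 1. On the sphere, $|\xi-\eta|^{-2k}=2^{-k}(1-\xi\cdot\eta)^{-k}$ is a convex function of $\xi\cdot\eta$. Over the two balanced portions, $\xi\cdot\eta$ has mean zero. So these portions alone contribute at least $2^{-k}\omega_k^2$.

The proof of Theorem 3 has a parallel in the method by which DeTurck and Gluck (2005) found their linking integrals. They build a magnetic field from the fundamental solution of a shifted Laplacian, and verify a pointwise form of Maxwell's equation, in the hyperbolic case by linear algebra in Minkowski space. Integration over a spanning surface then converts points of intersection into a boundary integral.

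We use an electric field in place of the magnetic one, and a pointwise inequality in place of their identity. The spanning surfaces are minimal and lie in $H^{n+1}$. Linking forces them to meet, and we put the charge at a meeting point.

Several ideas are borrowed.

- Bombieri and Simon (1983) solved Gehring's link problem by spanning one component with an area minimizer.

- Minimizers in hyperbolic space, and their monotonicity formula, are due to Anderson (1982). Fine (2021) and Nguyen (2023) study minimal surfaces in $H^4$ bounded by links.

- Comparison of Green's functions on minimal submanifolds goes back to Cheng, Li and Yau (1984).

- Brendle and Hung (2017), and Naff and Zhu (2022) in constant curvature, used singular vector fields to bound the area of a minimal submanifold through a prescribed point. The case $f(\xi)=(1-a\cdot\xi)^{-k}$, $|a|<1$, of inequality (15.1) below corresponds to the hyperbolic estimate of Naff and Zhu in a ball of infinite radius.

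- Centering one measure by a Möbius transformation is the device of Hersch (1970) and of Li and Yau (1982). Two given measures cannot in general be centered together, which is why Theorem 3 allows weights.

# B. A VECTOR FIELD IN HYPERBOLIC SPACE

## 5. The hyperboloid and the Klein ball.

Give $R\times R^{n+1}$ the form $\langle X,Y\rangle=X_0Y_0-X_1Y_1-\dots-X_{n+1}Y_{n+1}$. Let
$$H^{n+1}=\{X:\ \langle X,X\rangle=1,\ X_0>0\},$$
with Riemannian metric $v\cdot w=-\langle v,w\rangle$. Put $o=(1,0)$.

In parts B and C, $\alpha$ denotes distance from $o$. Thus $X=(\cosh\alpha,\ \sinh\alpha\ \xi)$ with $\xi\in S^n$, and the metric is $d\alpha^2+\sinh^2\alpha\,|d\xi|^2$.

The ***Klein coordinates*** $u_j=X_j/X_0$ define a diffeomorphism $u=\tanh\alpha\ \xi$ from $H^{n+1}$ onto the open unit ball, which takes geodesics to straight segments. It multiplies radial lengths by $\operatorname{sech}^2\alpha$ and transverse lengths by $\operatorname{sech}\alpha$. Hence its differential has operator norm
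$$|du|\le\operatorname{sech}\alpha .\tag{5.1}$$

Each isometry $A$ of $H^{n+1}$ is the restriction of a linear map. It induces a Möbius transformation $T$ of $S^n$ by the rule that $A(1,x)$ is a positive multiple of $(1,Tx)$. All Möbius transformations arise in this way.

Fix $k\ge1$ and put $m=k+1$. If $P$ is a tangent $m$-plane with orthonormal basis $e_1,\dots,e_m$, and $W$ is a vector field, we write
$$\operatorname{div}_PW=\sum_i\nabla_{e_i}W\cdot e_i .$$
We write $\nabla^P$ for the component of a gradient along $P$.

The Hessian of each linear coordinate $X_j$ is $X_j$ times the metric. So for every $P$,
$$\operatorname{div}_P\nabla X_j=m\,X_j\qquad(j=0,\dots,n+1).\tag{5.2}$$

## 6. The kernel function.

Define
$$g(\alpha)=\int_\alpha^\infty\frac{dt}{\cosh^2t\ \sinh^kt}\,.$$

The function $\psi=\cosh\alpha\ g(\alpha)$ satisfies $\Delta\psi-m\psi=-\omega_k\,\delta$ on $H^m$. For example, $\psi=\cosh\alpha\,\log\coth(\alpha/2)-1$ when $m=2$, and $\psi=e^{-2\alpha}\operatorname{csch}\alpha$ when $m=3$. The shift by $m$ is chosen to match (5.2).

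All that we use is the definition of $g$, which gives $g>0$ and
$$\cosh^2\alpha\ \nabla g=-\frac{\nabla\alpha}{\sinh^k\alpha}\,.\tag{6.1}$$

## 7. Statement of the Key Lemma.

Let $f$ be a smooth function on $R^{n+1}$, with second derivatives $f_{ij}$, and put $F=f\circ u$. On $H^{n+1}-\{o\}$ define
$$W=\cosh^2\alpha\,\big(g\,\nabla F-F\,\nabla g\big).$$

**KEY LEMMA.** *For every tangent $m$-plane $P$ at a point other than $o$,*
$$\operatorname{div}_PW=g\cosh^2\alpha\sum_{i,j}f_{ij}(u)\,\nabla^Pu_i\cdot\nabla^Pu_j\ +\ F\,\frac{m\cosh\alpha}{\sinh^m\alpha}\,\big(1-|\nabla^P\alpha|^2\big).$$
*In particular, if $f$ is convex and nonnegative, then $\operatorname{div}_PW\ge0$.*

When we expand the divergence, the two terms containing $\nabla^Pg\cdot\nabla^PF$ cancel. This leaves
$$\operatorname{div}_PW=g\,\operatorname{div}_P(\cosh^2\alpha\,\nabla F)-F\,\operatorname{div}_P(\cosh^2\alpha\,\nabla g).$$
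We compute these two terms in turn.

## 8. The first term of the Key Lemma.

Since $\cosh\alpha=X_0$, we have
$$\cosh^2\alpha\ \nabla u_j=X_0\nabla X_j-X_j\nabla X_0 .$$
By (5.2), this field has zero divergence along every $m$-plane. The chain rule gives $\nabla F=\sum_jf_j(u)\nabla u_j$, and therefore
$$\operatorname{div}_P(\cosh^2\alpha\,\nabla F)=\cosh^2\alpha\sum_{i,j}f_{ij}(u)\,\nabla^Pu_i\cdot\nabla^Pu_j .$$
If $f$ is convex, the sum is the trace of a product of two positive semidefinite matrices, so it is nonnegative.

## 9. The second term of the Key Lemma.

We have $\nabla X_0=\sinh\alpha\,\nabla\alpha$. By (6.1) and (5.2),
$$-\operatorname{div}_P(\cosh^2\alpha\,\nabla g)=\operatorname{div}_P\frac{\nabla X_0}{\sinh^m\alpha}=\frac{m\cosh\alpha}{\sinh^m\alpha}-\frac{m\cosh\alpha}{\sinh^m\alpha}\,|\nabla^P\alpha|^2 .$$
This is nonnegative because $|\nabla\alpha|=1$. The Key Lemma is proved.

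## 10. The field near the charge and near infinity.

By (6.1) and (5.1),
$$\big|\sinh^k\alpha\ W-F\,\nabla\alpha\big|\ \le\ C\,\sinh^k\alpha\,\cosh\alpha\ g(\alpha),$$
where $C$ bounds the gradient of $f$ on the unit ball.

As $\alpha\to0$, the kernel $g$ is of order $\alpha^{1-k}$, or of order $\log(1/\alpha)$ if $k=1$. As $\alpha\to\infty$, it is of order $e^{-(k+2)\alpha}$. Hence
$$\sinh^k\alpha\ W-F\,\nabla\alpha\ \longrightarrow\ 0\quad\text{uniformly, as }\alpha\to0\text{ and as }\alpha\to\infty .\tag{10.1}$$

# C. PROOF OF THE BALANCING THEOREM

## 11. Plan of the proof.

*Step 1.* We show that if a mass minimizer passes through $o$, then the integral of $|W|$ over its boundary is at least $\omega_kf(0)$.

*Step 2.* We move $M$ and $N$ in from infinity to a large sphere and span each by a mass minimizer. The minimizers meet at a point which stays bounded as the sphere grows.

*Step 3.* We move that point to $o$, pass to the limit, and obtain the weights by convex duality.

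## 12. Some facts that we will use.

Our spanning surfaces are compactly supported integral $m$-currents $\Sigma$, with mass measure $\|\Sigma\|$. The following facts are standard; see Federer and Fleming (1960) and Simon (1983).

**(a)** Integral currents with a given boundary, bounded mass and support in a given compact set form a sequentially compact family, on which mass is lower semicontinuous. Pushing forward by a 1-Lipschitz map does not increase mass.

**(b)** Under the flow of a smooth vector field $Y$, the initial rate of change of mass is $\int\operatorname{div}_\Sigma Y\,d\|\Sigma\|$. Here the divergence is taken along the tangent planes of $\Sigma$.

**(c)** At $\|\Sigma\|$-almost every point, the dilations of $\Sigma$ converge as varifolds to an $m$-plane with a positive integer multiplicity $\theta$. Such points are dense in the support.

**(d)** In a relatively open subset of a closed Euclidean ball, the homology of integral currents agrees with singular homology.

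Let $\Gamma\subset H^{n+1}$ be a smooth closed oriented $k$-dimensional submanifold. It bounds a cone inside its convex hull. By (a), among currents in that hull with boundary $\Gamma$, there is one of least mass.

Nearest-point projection onto the hull is 1-Lipschitz and fixes $\Gamma$. So this current has least mass among all those in $H^{n+1}$ with boundary $\Gamma$. We call it a ***minimizer spanning*** $\Gamma$.

## 13. Gauss's law on a minimizer.

**PROPOSITION 1.** *Let $\Sigma$ be a minimizer spanning $\Gamma$, and suppose that $o$ lies in the support of $\Sigma$ but not on $\Gamma$. If $f$ is smooth, convex and nonnegative, then*
$$\int_\Gamma|W|\ \ge\ \omega_k\,f(0).$$

**Proof.** Let $Y$ be a smooth compactly supported vector field. Move $\Sigma$ by the flow of $-Y$ for a short time $t>0$, and attach the collar swept out by $\Gamma$, oriented so that the boundary is again $\Gamma$. The collar has mass at most $t\int_\Gamma|Y|+O(t^2)$. Minimality and (b) give
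$$\int\operatorname{div}_\Sigma Y\ d\|\Sigma\|\ \le\ \int_\Gamma|Y| .\tag{13.1}$$
No regularity of $\Sigma$ is needed here.

Suppose first that $o$ is one of the points in (c). Let $\chi$ be a smooth nondecreasing function which is $0$ on $[0,\tfrac12]$ and $1$ on $[1,\infty)$. Take $\varepsilon$ less than the distance from $o$ to $\Gamma$. Apply (13.1) to $Y=\chi(\alpha/\varepsilon)W$, cut off outside a ball containing $\Sigma$.

By the Key Lemma we may discard the term $\chi\operatorname{div}_\Sigma W$. This leaves
$$\int_\Gamma|W|\ \ge\ \int\frac1\varepsilon\,\chi'(\alpha/\varepsilon)\ \nabla^\Sigma\alpha\cdot W\ d\|\Sigma\| .$$
The integrand is supported where $\varepsilon/2\le\alpha\le\varepsilon$. There (10.1) shows that
$$\alpha^k\,\nabla^\Sigma\alpha\cdot W-f(0)\,|\nabla^\Sigma\alpha|^2\ \longrightarrow\ 0$$
uniformly as $\varepsilon\to0$.

Dilate by $1/\varepsilon$ and use (c). On the limiting plane the radial direction is tangent, so the right side converges to
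$$\theta\,f(0)\int_{R^m}\chi'(|z|)\,|z|^{-k}\,dz=\theta\,\omega_k\,f(0)\ \ge\ \omega_k\,f(0).$$

In general, choose points $o_j\to o$ as in (c), and isometries $A_j$ tending to the identity with $A_jo_j=o$. The inequality holds for each $A_j\Gamma$. It passes to the limit because $W$ is continuous near $\Gamma$. ∎

## 14. The two minimizers meet.

For $0<r<1$, let $M_r$ and $N_r$ be the submanifolds of $H^{n+1}$ whose Klein images are $rM$ and $rN$. Choose minimizers $\Sigma_r$ and $\Sigma'_r$ spanning them.

**PROPOSITION 2.** *If $Lk(M,N)\ne0$, then the supports of $\Sigma_r$ and $\Sigma'_r$ have a common point $Q_r$. All such points lie in a compact subset of $H^{n+1}$ which is independent of $r$.*

**Proof.** We work in Klein coordinates, where hyperbolic and Euclidean convex hulls agree. The two supports lie in $r\operatorname{conv}M$ and $r\operatorname{conv}N$, and hence in the closed ball of radius $r$.

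Suppose that the supports are disjoint, and choose disjoint relatively open neighborhoods of them in this ball. By (d), the cycles $rM$ and $rN$ bound singular chains in these neighborhoods. The linking number of two cycles in the boundary of a ball is, up to sign, the intersection number of chains which they bound in the ball. So $Lk(M,N)=0$, contrary to hypothesis.

For the second statement, the hull $\operatorname{conv}M$ meets $S^n$ only in $M$, and likewise for $N$. Since $M$ and $N$ are disjoint, the compact set $\operatorname{conv}M\cap\operatorname{conv}N$ misses $S^n$. It therefore lies in a ball $|u|\le r_0<1$, and so does every common point of the supports. ∎

## 15. Passing to infinity.

Choose a sequence $r\to1$ along which $Q_r$ converges. Choose isometries $A_r$ with $A_rQ_r=o$ which converge to an isometry $A$. Let $T$ be the Möbius transformation induced by $A$.

**PROPOSITION 3.** *For every nonnegative convex function $f$ on $R^{n+1}$,*
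$$\int_{TM}f(\xi)\,d\xi\ \ge\ \omega_k\,f(0)\qquad\text{and}\qquad\int_{TN}f(\eta)\,d\eta\ \ge\ \omega_l\,f(0).\tag{15.1}$$

**Proof.** By mollifying, we may assume that $f$ is smooth. For $r$ near $1$, Proposition 1 applies to $A_r\Sigma_r$ and gives
$$\int_{A_rM_r}|W|\ \ge\ \omega_k\,f(0).$$

Parametrize $A_rM_r$ by $x\in M$, writing
$$\big(\cosh\alpha_r(x),\ \sinh\alpha_r(x)\ \xi_r(x)\big)=(1-r^2)^{-1/2}\,A_r(1,rx).$$
The maps $x\mapsto A_r(1,rx)$ converge in $C^1$ to $x\mapsto A(1,x)$, which is a positive multiple of $(1,Tx)$. It follows that $\xi_r\to T$ in $C^1$ on $M$, and that $\alpha_r\to\infty$ uniformly. It also follows that $d\log\cosh\alpha_r$ stays bounded, and hence so does $d\alpha_r$.

The volume element of $A_rM_r$, divided by $\sinh^k\alpha_r$, is the volume element of the metric
$$|d\xi_r|^2+\frac{d\alpha_r^2}{\sinh^2\alpha_r}$$
on $M$. It therefore converges uniformly to the volume element of $TM$. By (10.1), the function $\sinh^k\alpha_r\,|W|$ converges uniformly to $f(Tx)$. This proves the first inequality.

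The support of $A_r\Sigma'_r$ also contains $o$. The same argument, with $l$ in place of $k$, proves the second. ∎

## 16. Proof of Theorem 3.

Consider the set
$$Z=\Big\{\Big(\int_{TM}\rho\,d\xi,\ \int_{TM}\rho\,\xi\,d\xi\Big):\ 0\le\rho\le1\Big\}\ \subset\ R\times R^{n+1}.$$
It is convex, and it is compact because the admissible weights form a weak-$*$ compact subset of $L^\infty$.

Given $(a,v)\in R\times R^{n+1}$, the largest value on $Z$ of the Euclidean inner product with $(a,v)$ is
$$\int_{TM}\max(a+v\cdot\xi,\ 0)\,d\xi .$$
The integrand is convex and nonnegative. By Proposition 3, the integral is at least $\omega_k\max(a,0)\ge\omega_k\,a$.

So no hyperplane strictly separates the point $(\omega_k,0)$ from $Z$, and this point belongs to $Z$. That is, $TM$ is balanced. The same reasoning applies to $TN$. ∎

# D. PROOFS OF THE ENERGY INEQUALITIES

## 17. The energy from the new viewpoint.

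Let $A$ be any isometry of $H^{n+1}$, with Möbius transformation $T$. Write $Ao=(\cosh t,\,-\sinh t\ e)$, where $t\ge0$ and $e\in S^n$. Then $t=0$ exactly when $T$ is an isometry of $S^n$.

If $\xi=Tx$, then
$$A^{-1}(1,\xi)=b(\xi)\,(1,x),\qquad\text{where}\quad b(\xi)=\langle(1,\xi),Ao\rangle=\cosh t+\sinh t\ e\cdot\xi .$$
Since $A$ preserves the Minkowski form, for $\eta=Ty$ we get
$$|x-y|^2=\frac{2\,(1-\xi\cdot\eta)}{b(\xi)\,b(\eta)} .$$
In particular, $dx=b(\xi)^{-k}d\xi$ and $dy=b(\eta)^{-l}d\eta$. Put $p=s/2-k$ and $q=s/2-l$, so that $p\le q$. Then
$$E_s(M,N)=2^{-s/2}\int_{TM\times TN}(1-\xi\cdot\eta)^{-s/2}\,b(\xi)^p\,b(\eta)^q\,d\xi\,d\eta .\tag{17.1}$$

**LEMMA.** *Let $\mu$ be a probability measure on $S^n$ with no atoms and with center of mass $0$. Then*
$$0\ \le\ \int\log b\ d\mu\ \le\ \log\cosh t .$$
*If $t>0$, the first inequality is strict, and the second is strict unless $e\cdot\xi=0$ almost everywhere.*

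**Proof.** The case $t=0$ is trivial. For $t>0$, the function $w\mapsto\log(\cosh t+w\sinh t)$ is strictly concave on $[-1,1]$ and equals $\pm t$ at $w=\pm1$. Hence $\log b(\xi)>t\,e\cdot\xi$ for $\xi\neq\pm e$, and integration gives the first inequality. The second is Jensen's inequality, since $\int b\,d\mu=\cosh t$. ∎

## 18. Proof of Theorem 2, the inequality.

Take $T$ from Theorem 3, with weights $\rho$ on $TM$ and $\sigma$ on $TN$. Then $d\mu=\rho\,d\xi/\omega_k$ and $d\nu=\sigma\,d\eta/\omega_l$ are probability measures to which the Lemma applies. Since $\rho\sigma\le1$, formula (17.1) gives
$$\frac{2^{s/2}E_s(M,N)}{\omega_k\,\omega_l}\ \ge\ \int\Big(\int(1-\xi\cdot\eta)^{-s/2}\,b(\xi)^p\,d\mu(\xi)\Big)\,b(\eta)^q\,d\nu(\eta).\tag{18.1}$$

For $w<1$ we have
$$(1-w)^{-s/2}\ \ge\ e^{sw/2},\quad\text{with equality only at }w=0.\tag{18.2}$$
Insert this in the inner integral, apply Jensen's inequality to the exponential, and use $\int\xi\cdot\eta\ d\mu(\xi)=0$. The result is
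$$\frac{2^{s/2}E_s(M,N)}{\omega_k\,\omega_l}\ \ge\ \exp\Big(p\int\log b\ d\mu\Big)\ \int b^q\,d\nu .\tag{18.3}$$
It remains to show that the right side is at least $1$.

**Case 1: $p\ge0$.** Then $q\ge0$ as well. By the Lemma the first factor is at least $1$, and
$$\int b^q\,d\nu\ \ge\ \exp\Big(q\int\log b\ d\nu\Big)\ \ge\ 1 .$$

**Case 2: $p<0$.** Then $s<2k$, which our hypotheses allow only if $k\ge l+2$. So $q\ge(k-l)/2\ge1$, and $p+q=s-k-l\ge0$. By the Lemma, the first factor is at least $\cosh^pt$. By Jensen's inequality, the second is at least $\cosh^qt$. Their product is at least $\cosh^{p+q}t\ge1$.

This proves the inequality. ∎

## 19. Proof of Theorem 2, the cases of equality.

Suppose that equality holds. The integrand in (17.1) is positive, so equality in (18.1) forces $\rho=\sigma=1$ almost everywhere. Equality in (18.2), together with continuity, then gives
$$\xi\cdot\eta=0\qquad\text{for all }\xi\in TM,\ \eta\in TN .$$

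Let $V$ be the linear span of $TM$, so that $TN\subset V^\perp$. We have $\dim V\ge k+1$ and $\dim V^\perp\ge l+1$, and these dimensions add up to $k+l+2$. So $TM$ is a closed $k$-manifold inside the $k$-sphere of $V$, and must be all of it. The same holds for $TN$. Thus $(TM,TN)$ is a standard link.

If $t=0$, then $(M,N)$ is itself standard. Suppose that $t>0$.

In Case 1, the Lemma gives $\int\log b\,d\nu>0$, so equality forces $q=0$ and hence $p=0$. This means that $k=l$ and $s=2k$.

In Case 2, equality forces $p+q=0$, and the Lemma forces $e\in V^\perp$. Then $b$ is not constant on $TN$, so equality in Jensen's inequality forces $q=1$. This means that $k=l+2$ and $s=k+l$.

Note also that $N$ is a great sphere exactly when the subspace $A^{-1}(R\times V^\perp)$ contains $o$. This happens exactly when $t=0$ or $e\in V^\perp$. So every case of equality is on our list.

Conversely, let $(TM,TN)$ be standard. If $t=0$, or if $p=q=0$, then (17.1) gives equality at once. If $e\in V^\perp$, it gives
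$$E_s(M,N)=2^{-s/2}\,\omega_k\,\omega_l\ \cosh^pt\int b^q\,d\nu ,\tag{19.1}$$
where $\nu$ is the uniform probability measure on $TN$. For $p=-1$ and $q=1$, the last two factors cancel. This completes the proof of Theorem 2. ∎

**Comment.** If $k=l+1$ and $s=k+l$, then $p=-\tfrac12$ and $q=\tfrac12$. For $t>0$, strict concavity of the square root makes (19.1) smaller than the energy of the standard link, as asserted in section 2.

## 55. is not needed; we conclude with Theorem 1.

## 20. Proof of Theorem 1 and its Corollary.

On the sphere, $|x-y|=2\sin(\alpha/2)$. So setting (2) is the case $k=l$, $s=2k$ of Theorem 2.

In stereographic coordinates on $S^n$, and in the Poincaré ball model of $H^n$, the element of length is $\lambda(x)$ times the Euclidean one, where
$$\lambda(x)=\frac2{1+|x|^2}\qquad\text{and}\qquad\lambda(x)=\frac2{1-|x|^2}$$
respectively. In both cases,
$$D(\alpha(x,y))^2=\lambda(x)\,\lambda(y)\,|x-y|^2 .$$
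The two volume elements acquire the factors $\lambda(x)^k$ and $\lambda(y)^k$, which cancel those in $D^{2k}$. The three energies therefore agree under these identifications, as do the linking numbers. Settings (1) and (3) follow, with their cases of equality.

For the Corollary we use a theorem of Haefliger (1962): when $k\ge2$, smooth links of two $k$-spheres in $S^{2k+1}$ are classified up to isotopy by their linking number. A non-split link of this kind therefore has nonzero linking number, and Theorem 1 applies. ∎
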